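\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\proof{\noindent\emph{Proof: }}
\def\qed{\hfill$\blacksquare$\vspace{1.5ex}}
\begin{document}

\title{A smooth sphere that bends and changes its volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a $C^\infty$ embedded sphere in Euclidean three-space with a smooth
isometric bending along which the enclosed volume varies. Thus the bellows
conjecture, which is a theorem for polyhedra, is false for smooth surfaces.
\end{abstract}

In 1977 Connelly \cite{co} found an embedded polyhedral sphere that can be
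flexed while its faces stay rigid. It was soon noticed that the volume does not
change during the motion, and the assertion that this is always so became known
as the bellows conjecture. Sabitov \cite{sa} proved it for polyhedra in $\R^3$.
Another proof was given by Connelly, Sabitov and Walz \cite{csw}, and
Gaifullin \cite{ga} extended the result to all higher dimensions.

These proofs are algebraic. They show that the edge lengths leave only finitely
many values for the volume, and they say nothing about smooth surfaces.
For those, Almgren and Rivin \cite{ar} proved that a bending preserves the total
mean curvature. As for the volume, Sabitov conjectured that it is stationary
even under infinitesimal bendings. V.~Alexandrov \cite{al} confirmed this for
regular surfaces of revolution and showed that the infinitesimal statement fails
for polyhedra. Bleecker \cite{b1,b2} increased the volume by isometric
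deformations that either create moving creases or are only of class $C^1$.

The smooth case is tied to the old question of whether a closed smooth surface
can be bent at all, which is Problem 50 in Yau's list \cite{ya}. Recently Ghomi,
Qiu, Raffaelli and Zhang \cite{gq} obtained uncountably many noncongruent smooth
tight embeddings of a single metric, leaving open whether their surfaces admit
a continuous bending.

The purpose of this paper is to settle the bellows conjecture for smooth surfaces.

\begin{theorem}\label{main0}
There are a $C^\infty$ Riemannian metric on $\Sf^2$ and a $C^\infty$ map
$F\colon\R\times\Sf^2\to\R^3$ such that every $F(\lambda,\cdot)$ is an isometric
embedding and the volume it encloses is a nonconstant function of $\lambda$.
\end{theorem}

Surfaces that enclose different volumes are not congruent, so the bending is
nontrivial. Moreover, for some $\lambda$ the velocity of $F$ is an infinitesimal
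bending under which the volume is not stationary. Our surfaces are star-shaped.
They are not real analytic, and the change of volume is very small.

Each surface is a right cylinder over a plane curve, closed by two caps. The
cylinder follows any deformation of the curve that preserves length, and such a
deformation may change the area. The whole problem is to find a cap that is able
to follow the curve as well.

Our linear theory resembles the treatment of infinitesimal bendings by Dajczer and
Vlachos \cite{dv}, who completed work of Sbrana. They replace the bending by a
Codazzi tensor and arrive at the Moutard equation
$$
\varphi_{z_1z_2}+M\varphi=0.
$$
Then they reverse the process: the potential $M$ is chosen freely, and the
hypersurface is built from the equation. We also work with the Gauss and Codazzi
equations, and choose the surface to suit the linear equation. The cap consists
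of infinitely many rings that shrink to a point. The main part of each ring is
modeled on a saddle-shaped annulus whose infinitesimal bendings obey the Moutard
equation with $M=-16$. For this potential exactly one of the relevant Fourier
modes does not oscillate, and that mode carries the bending.

The other modes are errors, and they must be removed for all $\lambda$ at once by
a change of metric that is independent of $\lambda$. To do this we interrupt the
annulus by narrow and almost horizontal bands, called terraces. On a terrace the
response to the metric depends on $\lambda$ through the kernel
$(z-\cos(2\theta-\lambda))^{-1/2}$. Its Fourier coefficients are positive, and $z$
can be chosen so that they decay slightly more slowly than those of the error.
The Moutard equation then separates the frequencies.

Several classical ideas are used along the way. Studying chains of conical bands
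one Fourier mode at a time is due to Cohn-Vossen \cite{cv}. Lemma \ref{moments}
is an instance of the moment method of control theory; see Russell \cite{ru}.
The iteration with shrinking domains of analyticity follows the pattern of
Moser \cite{mo}, and making a solution die out through infinitely many layers
goes back to constructions such as that of Pli\'s \cite{pl}.

\section{Parametrizations}

We begin by writing the Gauss and Codazzi equations as an evolution of closed
curves. After that we introduce the spaces in which families of such curves
are measured.

\subsection{Surfaces swept out by closed curves}

Let $s$ vary in an interval $I$ and let $\theta\in\R$. All functions are
$2\pi$-periodic in $\theta$. A prime denotes $\partial/\partial s$ and a bar the
mean in $\theta$. By \emph{controls} we mean smooth functions $a(s)>0$ and
$c(s,\theta)$. They determine $\beta(s,\theta)$ and, up to a constant factor,
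$\rho(s)>0$ by
$$
\beta_\theta=c-\bar c,\qquad\bar\beta=0,\qquad\rho'=-a\bar c\rho .
$$
The associated metric is
\begin{equation}\label{metric}
\rho^2(a^2ds^2+\vartheta^2)\quad\mbox{where}\quad\vartheta=d\theta+a\beta\,ds .
\end{equation}
We fix a number $0<q\le1$, called the \emph{scale}, and consider the following
system for functions $K>0$ and $Y$:
$$
(S)\begin{cases}
K'=cH-aY_\theta+a(\beta K)_\theta\\
Y'=H_\theta+acY+a(\beta Y)_\theta
\end{cases}
\quad\mbox{where}\quad
H=\frac{a(\beta c)_\theta-c'}{q^2K}-\frac{aY^2}{K}.
$$
Define $\kappa>0$ and $\alpha\in(0,\pi)$ by $\kappa\cos\alpha=c$ and
$\kappa\sin\alpha=qK$.

\begin{proposition}\label{gc}
A smooth solution of $(S)$ determines, up to a rigid motion, an isometric
immersion $f\colon I\times\R\to\R^3$ of the metric (\ref{metric}) with the
following properties:
\begin{itemize}
\item[(i)] The curve $f(s,\cdot)/\rho(s)$ has unit speed, curvature $\kappa$ and
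torsion $\alpha_\theta-qY$. The unit normal of $f$ is
$e_3=\sin\alpha\,{\bf n}+\cos\alpha\,{\bf b}$, where ${\bf n}$ and ${\bf b}$ are
the principal normal and binormal of the curve.
\item[(ii)] If one of the curves $f(s,\cdot)$ is $2\pi$-periodic, then all are.
\end{itemize}
\end{proposition}

\proof Set $\omega^1=-\rho a\,ds$, $\omega^2=\rho\vartheta$ and
\begin{equation}\label{forms}
\omega_{12}=c\vartheta,\qquad\omega_{13}=q(H\,ds+Y\vartheta),\qquad
\omega_{23}=q(K\vartheta-aY\,ds).
\end{equation}
The definitions give $d\omega^1=\omega^2\wedge\omega_{21}$,
$d\omega^2=\omega^1\wedge\omega_{12}$ and
$\omega^1\wedge\omega_{13}+\omega^2\wedge\omega_{23}=0$. The Gauss equation
$d\omega_{12}=\omega_{13}\wedge\omega_{32}$ is the formula for $H$. The Codazzi
equations $d\omega_{23}=\omega_{21}\wedge\omega_{13}$ and
$d\omega_{13}=\omega_{12}\wedge\omega_{23}$ are the two equations in $(S)$.
Bonnet's theorem provides $f$ and a positive orthonormal frame with
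$df=\omega^1e_1+\omega^2e_2$ and $de_i=\sum_k\omega_{ik}e_k$. We have
${\bf n}=-\cos\alpha\,e_1+\sin\alpha\,e_3$ and
${\bf b}=\sin\alpha\,e_1+\cos\alpha\,e_3$, and $(i)$ follows.
By uniqueness, $f(s,\theta+2\pi)$ and $f(s,\theta)$ differ by a fixed rigid
motion. If one curve closes, this motion fixes its Frenet frame and is
the identity.\qed

We define $P$ and the \emph{state} $u=(X,W)$ by
\begin{equation}\label{state}
c^2=1-q^2P,\qquad K^2=P+2X,\qquad Y=W+\alpha_\theta/q .
\end{equation}
The curve in $(i)$ then has $\kappa^2=1+2q^2X$ and torsion $-qW$. Hence the state
depends only on the curve and the scale. Replacing $q$ by $q/n$ multiplies
$P,X,W$ by $n^2,n^2,n$, respectively.

\subsection{Analytic families of curves}

From now on the solutions depend on a parameter $\lambda\in\R$, while
\emph{the controls never depend on $\lambda$}. Thus all the immersions induce the
same metric. Put $\psi=2\theta-\lambda$. Let $\A_\sigma$ be the Banach algebra of
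real functions
$$
h=\sum_{k,d\in\Z}h_{kd}\,e^{i(k\psi+2d\theta)}\quad\mbox{with}\quad
\|h\|_\sigma=\sum|h_{kd}|\,e^{\sigma(|k|+|d|)}<\infty .
$$
We call $\sigma$ the \emph{width}. The norm of a pair is the sum of the norms.
The derivative $\partial_\theta$ is always taken at fixed $\lambda$, so it
multiplies $h_{kd}$ by $im$ where $m=2(k+d)$. In particular,
$\|h_\theta\|_{\sigma-\delta}\le\delta^{-1}\|h\|_\sigma$.

If $z=\cosh\eta$, then
\begin{equation}\label{factor}
z-\cos\psi=\tfrac12e^\eta(1-e^{-\eta+i\psi})(1-e^{-\eta-i\psi}).
\end{equation}
For $\eta\ge\sigma+\delta$ and $0<\delta\le1$, the binomial series yields
\begin{equation}\label{root}
\|(z-\cos\psi)^r\|_\sigma\le Cz^r\delta^{-2},\qquad |r|\le1 .
\end{equation}

A pair $(X,W)$ is \emph{symmetric} if $X$ is even and $W$ is odd under
$(\theta,\lambda)\mapsto(-\theta,-\lambda)$. Our controls will be even and
$\pi$-periodic in $\theta$, and all our states will be symmetric. For such a state,
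\begin{equation}\label{modes}
u-\bar u=\sum_{n\ge1,\;d\in\Z}(x_{nd}\cos\Theta_{nd},\,w_{nd}\sin\Theta_{nd}),
\qquad\Theta_{nd}=(n-d)\psi+2d\theta .
\end{equation}
We refer to $u_{nd}=(x_{nd},w_{nd})\in\R^2$ as a \emph{coefficient of frequency}
$m=2n$. The mean $\bar u$ takes care of itself, as we see next.

\begin{proposition}\label{mean}
Let $u$ be the state of a family of closed curves, with $\|u\|_\sigma\le1/4$ and
$0<\delta<\sigma\le2$. Then
$\|\bar u\|_{\sigma-\delta}\le C\delta^{-1}\|u\|_\sigma^2$, where $C$ does not
depend on $q$.
\end{proposition}

\proof Regard the point of the curve together with its Frenet frame as an element
$\Phi$ of the matrix group of rigid motions. Then
$$
\Phi_\theta=\Phi(\Omega_0+\Omega_1),\qquad\Omega_1=(\kappa-1)E_1-qWE_2 .
$$
Here $\Omega_0$, $E_1$ and $E_2$ generate the rotations about the axis of a unit
circle, about a binormal line and about a tangent line of it, respectively.
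The monodromy along $t\mapsto(\psi+2t,\theta+t)$, $0\le t\le2\pi$, is holomorphic
in the domain $|{\rm Im}\,\psi|,|{\rm Im}\,2\theta|<\sigma$. It is the identity
at real points, hence everywhere. Since $e^{2\pi\Omega_0}$ is the identity and
$|\Omega_1|\le Cq\|u\|_\sigma$, variation of constants gives
$$
\int_0^{2\pi}e^{t\Omega_0}\Omega_1e^{-t\Omega_0}dt=O(q^2\|u\|_\sigma^2).
$$
Average this relation under conjugation by the group $e^{t\Omega_0}$. The average
of $E_1$ is the rotation about the axis and that of $E_2$ is a nonzero translation
along the axis. These are linearly independent, so the means of $\kappa-1$ and
$qW$ are $O(q^2\|u\|_\sigma^2)$. As $\kappa-1=q^2X+O(q^4|X|^2)$, we obtain
$|\bar u|\le C\|u\|_\sigma^2$ on the complex domain. Only terms with $d=-k$
occur in $\bar u$. By Cauchy's estimate their coefficients are at most
$C\|u\|_\sigma^2e^{-2\sigma|k|}$, and the result follows.\qed

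\section{A class of annuli}

This section deals with the linear theory on two kinds of annuli of revolution.
Its goal is Proposition \ref{inverse}, which will be used to cancel errors.
\vspace{1ex}

Suppose that $P=p^2$, where $p>0$ depends only on $s$. We call $p$ the
\emph{slope}. Then $(K,Y)=(p,0)$ solves $(S)$, and describes a surface of
revolution with state $u=0$. Linearizing there, letting $q\to0$ and using a
variable $t$ with $t'=a$, we are led to the \emph{linear model}
\begin{equation}\label{model}
X_t=-X_{\theta\theta}-pW_\theta,\qquad
W_t=(1+\partial_\theta^2)(W+X_\theta/p).
\end{equation}
Its accuracy is estimated in Lemma \ref{annulus}. Under (\ref{model}) the mean
evolves as $(\bar X,e^t\bar W)$, and a coefficient of frequency $m$ satisfies
$$
(x,w)_t=(mx-pw)\big(m,(m^2-1)/p\big).
$$

A \emph{cone} is an annulus of constant slope. A cone of length $t$ acts by
\begin{equation}\label{cone}
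(x,w)\mapsto(x,w)+(e^t-1)(mx-pw)\big(m,(m^2-1)/p\big).
\end{equation}

\begin{lemma}\label{cones}
Let ${\cal K}$ be a compact subset of $\{x<0\le w\}$. There is $C$ such that, for
any $v\in{\cal K}$ and $x_*,w_*\in(0,1]$, some four consecutive cones of lengths
at most $C$ and slopes in $[1/C,C/w_*]$ take the coefficient $v$ of frequency $2$
to $(-x_*,w_*)$.
\end{lemma}

\proof Start from $(x_0,w_0)$ with $x_0>0\ge w_0$. A cone of slope one adds any
positive multiple of $(2,3)$, and so we can reach a point $(x_1,2w_*)$ with
$x_1\ge x_0$. By (\ref{cone}), the cone with
$$
p=\frac{3(x_1+x_*)}{2w_*},\qquad e^t-1=\frac{x_1+x_*}{2(x_1+3x_*)}
$$
takes this point to $(-x_*,w_*)$. In particular two cones take $-v$ to $(-1,1)$,
and hence $v$ to $(1,-1)$. Two more take $(1,-1)$ to $(-x_*,w_*)$. The bounds are
clear from the formulas.\qed

The \emph{Moutard annulus} is the one with slope $p=e^{15t}$. Let $U(t)$ be the
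solution operator of (\ref{model}) on it, starting at $t=0$. On coefficients of
frequency $m$ it is
$$
U_m(t)=\begin{bmatrix}e^{8t}&0\\0&e^{-7t}\end{bmatrix}e^{tD_m},\qquad
D_m=\begin{bmatrix}m^2-8&-m\\m^3-m&8-m^2\end{bmatrix}.
$$
We have $D_m^2=(64-15m^2)I$. Thus $\varphi=e^{-8t}X$ satisfies
$\varphi_{z_1z_2}-16\varphi=0$ in the coordinates $z_{1,2}=t\pm\theta/\sqrt{15}$.
Moreover,
\begin{equation}\label{exp}
e^{tD_{2n}}=\cos(\xi_nt)I+\frac{\sin(\xi_nt)}{\xi_n}D_{2n},\qquad
\xi_n=\sqrt{60n^2-64},
\end{equation}
where $\xi_1=2i$ and $\xi_n\ge n$ for $n\ge2$. For bounded $t$, the matrices
$U_m(t)^{\pm1}$ therefore grow at most polynomially in $m$. The state that will
carry the bending is $u_*=(-\cos\psi,\sin\psi)$. It satisfies
\begin{equation}\label{base}
U(t)u_*=(-e^{6t}\cos\psi,\;e^{-9t}\sin\psi).
\end{equation}

\begin{lemma}\label{moments}
Let ${\bf e}=(0,1)$. There are an integer $L$, a compact interval $J\subset(0,L)$
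and a function $0\le b\in C_c^\infty(0,L)$, positive on $J$, such that:
\begin{itemize}
\item[(i)] $\int b(t)U_{2n}(t)^{-1}{\bf e}\,dt=0$ for all $n\ge2$.
\item[(ii)] Given $n\ge1$ and $v\in\R^2$, there is a smooth $g$ supported in $J$
such that $\int g(t)U_{2k}(t)^{-1}{\bf e}\,dt=\delta_{nk}v$ for all $k\ge1$, and
$\|g\|_{C^r}\le C_rn^{C_r}|v|$ for all $r$.
\end{itemize}
\end{lemma}

\proof With $\zeta^2=(\xi^2+64)/60$, the function
$$
S_n(\xi)=\frac{\sin\pi\zeta}{\zeta(\zeta^2-n^2)}
$$
is even and entire of exponential type $\pi/\sqrt{60}$, and $|S_n|\le\pi$ on $\R$.
It vanishes at $\xi_k$ for $k\ne n$, and $|S_n(\xi_n)|=\pi/(2n^2)$. Let $G$ be the
square of the Fourier transform of an even nonnegative test function of integral
one. Then $G(0)=1$ and $G\ge0$ on $\R\cup i\R$. The function
$$
S_n(\xi)\big(G(\xi-\xi_n)+G(\xi+\xi_n)\big)
$$
is even, is real and rapidly decreasing on $\R$, and has modulus at least
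$\pi/(2n^2)$ at $\xi_n$. Divide it by its value at $\xi_n$. By the Paley--Wiener
theorem, the result is the Fourier transform of an even real function $\chi_n$
supported in an interval $[-L_0,L_0]$ independent of $n$. Fourier inversion
gives $\|\chi_n\|_{C^r}\le C_rn^{r+2}$. From (\ref{exp}) and integration by parts,
\begin{equation}\label{bi}
\int\chi_ne^{-tD_{2k}}dt=\delta_{nk}I,\qquad
\int\frac{d\chi_n}{dt}\,e^{-tD_{2k}}dt=\delta_{nk}D_{2k}.
\end{equation}

Take an even function $0\le b_0\in C_c^\infty(-1/2,1/2)$ equal to one on
$[-1/4,1/4]$, and set
$$
b_1(t)=b_0(t/L)-\sum_{n\ge2}\chi_n(t)\int b_0(y/L)\cos(\xi_ny)\,dy .
$$
The integrals are $O(L(Ln)^{-r})$ for every $r$. Hence the series converges in
$C^\infty$, and its sum has modulus less than $1/2$ once $L\ge4L_0$ is large.
Fix such an $L$. Since $U_m(t)^{-1}{\bf e}=e^{7t}e^{-tD_m}{\bf e}$, part $(i)$ holds
for $b(t)=e^{-7t}b_1(t-L/2)$ and $J=[L/2-L_0,L/2+L_0]$.

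For $(ii)$, write $e^{LD_{2n}/2}v=\mu_1{\bf e}+\mu_2D_{2n}{\bf e}$. This is possible
with $|\mu_i|\le Cn^C|v|$ because $D_m{\bf e}=(-m,8-m^2)$. By (\ref{bi}) we may take
$g(t)=e^{-7t}(\mu_1\chi_n+\mu_2\,d\chi_n/dt)(t-L/2)$.\qed

We write $\Lo=\partial_\theta^3+\partial_\theta$.

\begin{proposition}\label{inverse}
Let $3/2\le\sigma\le2$ and $0<\delta\le1/8$. Set $z_1=\cosh(\sigma-2\delta)$,
$z_2=\cosh(\sigma-\delta)$ and $h_i=\sqrt{z_i-\cos\psi}$. For any symmetric pair
$v$ in $\A_\sigma$ with $\bar v=0$ there are functions $g_1(t,\theta)$ and
$g_2(t,\theta)$, even in $\theta$, independent of $\lambda$ and vanishing for
$t\notin J$, such that
\begin{equation}\label{solve}
\sum_{i=1}^2\int_0^LU(t)^{-1}\big(0,\Lo(g_i/h_i)\big)\,dt=v
\end{equation}
and $\|\partial_t^rg_i\|_{\sigma-\delta}\le C_r\delta^{-C_r}\|v\|_\sigma$ for all $r\ge0$.
\end{proposition}

\proof Expand $(z-\cos\psi)^{-1/2}=\sum_{k\in\Z}Q_{|k|}(z)e^{ik\psi}$. Up to a
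constant factor, the $Q_k$ are the classical toroidal Legendre functions. With
$z=\cosh\eta$, formula (\ref{factor}) gives
$$
Q_k=\sqrt2\,\sum_{i\ge0}\gamma_i\gamma_{i+k}e^{-(2i+k+1/2)\eta},\qquad
\gamma_i=4^{-i}\binom{2i}{i}\in\Big[\frac1{2i+1},1\Big].
$$
So $Q_k$ is positive and decreasing, and
\begin{equation}\label{Q}
C^{-1}(1+k)^{-1}e^{-k\eta}\le Q_k\le Ce^{-k\eta}\quad\mbox{for}\quad1\le\eta\le3 .
\end{equation}
The function $\phi=(z-\cos\psi)^{-1/2}$ satisfies
$((z^2-1)\phi_z)_z+\phi_{\psi\psi}+\phi/4=0$. Therefore
$((z^2-1)Q_{k,z})_z=(k^2-1/4)Q_k$. For $0\le k<l$, integrating from infinity gives
$$
(z^2-1)(Q_{k,z}Q_l-Q_kQ_{l,z})=(l^2-k^2)\int_z^\infty Q_kQ_l ,
$$
since the left hand side is $O(z^{-k-l})$ as $z\to\infty$. Keep only the part of
the integral up to $\cosh(\eta+1/l)$ and use (\ref{Q}). We obtain
$(\log(Q_k/Q_l))_z\ge C^{-1}l^{-3}$ for $1\le\eta\le2$. Consequently, the numbers
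$\varrho_k=Q_k(z_2)/Q_k(z_1)\le1$ satisfy
\begin{equation}\label{gap}
\varrho_k-\varrho_l\ge C^{-1}\delta\,l^{-3}\varrho_k
\ge C^{-1}\delta\,l^{-3}\varrho_l .
\end{equation}

We look for $g_i=\sum_{d\ge0}g_{id}(t)\cos2d\theta$. For $m=2n$, set
$$
\mu_{ind}=(m^3-m)\int g_{id}(t)U_m(t)^{-1}{\bf e}\,dt\in\R^2 .
$$
The part of $\cos(2d\theta)/h_i$ of frequency $m$ is
$$
Q_k(z_i)\cos\Theta_{nd}+Q_l(z_i)\cos\Theta_{n,-d},\qquad k=|n-d|,\quad l=n+d,
$$
and $\Lo\cos\Theta_{n,\pm d}=(m^3-m)\sin\Theta_{n,\pm d}$. For $d=0$, equation
(\ref{solve}) is thus satisfied by $\mu_{1n0}=v_{n0}/(2Q_n(z_1))$ and
$\mu_{2n0}=0$. For $d>0$ it reads
$$
\mu_{1nd}+\varrho_k\mu_{2nd}=\frac{v_{nd}}{Q_k(z_1)},\qquad
\mu_{1nd}+\varrho_l\mu_{2nd}=\frac{v_{n,-d}}{Q_l(z_1)},
$$
where $k<l$. By (\ref{Q}) and (\ref{gap}), in either case we have a solution with
$$
|\mu_{ind}|\le C\delta^{-1}l^4
\big(|v_{nd}|e^{(\sigma-\delta)k}+|v_{n,-d}|e^{(\sigma-\delta)l}\big).
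$$
Define $g_{id}$ as the sum over $n$ of the functions given by Lemma
\ref{moments}$(ii)$ for the vectors $\mu_{ind}/(m^3-m)$. Then
$$
\|\partial_t^rg_i\|_{\sigma-\delta}\le
C_r\sum_{n,d}n^{C_r}|\mu_{ind}|e^{(\sigma-\delta)d}.
$$
The weights of $v_{nd}$ and $v_{n,-d}$ in $\|v\|_\sigma$ are $e^{\sigma(k+d)}$ and
$e^{\sigma(l+d)}$. Since $n\le l\le k+2d$, the spare factors $e^{-\delta(k+d)}$ and
$e^{-\delta(l+d)}$ absorb the powers of $n$ and $l$ at the cost of a power of
$1/\delta$.\qed

\section{The main result}

We now state the result on caps from which Theorem \ref{main0} follows.
\vspace{1ex}

An \emph{isometric bending} of a Riemannian surface $\Sigma$ is a family of
isometric immersions $f_\lambda\colon\Sigma\to\R^3$, $\lambda\in\R$, that is
$C^\infty$ as a map on $\R\times\Sigma$.

Let $\gamma_\lambda\colon\R/2\pi\Z\to\R^2\times\{0\}$ be a smooth family of closed
curves of unit speed, with positive signed curvature $\kappa$ and centroid at the
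origin. We call the family \emph{$(q,\e)$-admissible} if $\kappa^2=1+2q^2X$, where
$X\in\A_2$ is even and
$$
\|X+\e\cos\psi\|_2\le\e^{3/2}.
$$
If $X$ depends only on $\psi$, then the curves are congruent to each other and
merely slide along themselves. In general an admissible family changes shape.

\begin{theorem}\label{main}
There are arbitrarily small $q,\e>0$ with the following property. For any
$(q,\e)$-admissible family $\gamma_\lambda$ there are a smooth metric on the closed
disc $D$ and an isometric bending $f_\lambda\colon D\to\R^3$ such that:
\begin{itemize}
\item[(i)] Near $\partial D$ we have
$f_\lambda(\theta,y)=\gamma_\lambda(\theta)-(0,0,y)$, in collar coordinates with
$y\ge0$ that do not depend on $\lambda$.
\item[(ii)] If $o=(0,0,\ell)$ with $1\le\ell\le2$, then $\<o-f_\lambda,e_3\>>0$ on
$D$. Here $e_3$ is the unit normal that along $\partial D$ is the inner normal of
$\gamma_\lambda$.
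\end{itemize}
\end{theorem}

The proof takes up the next two sections. The passage to closed surfaces is
carried out in Section 6.

\section{Existence and estimates}

In this section we solve $(S)$ on the three kinds of pieces that make up the cap.
All three cases rest on the following quantitative version of the
Cauchy--Kovalevskaya theorem. It is in the spirit of Nishida \cite{ni}, with
time-dependent Fourier weights as in Foias and Temam \cite{ft}.
\vspace{1ex}

Let $0<\delta\le1$ and $\sigma_s=\sigma-4\delta s>0$ for $0\le s\le1$. Consider
an equation
\begin{equation}\label{ck}
y'=\Lambda(s)y+R(s,y)+S(s,y)y_\theta
\end{equation}
for a pair $y$. We assume that $\Lambda(s)$ acts on each Fourier coefficient by a
matrix, smooth in $s$ and affine in $m$, whose propagator from $s_0$ to $s\ge s_0$
has norm at most $Me^{\delta|m|(s-s_0)}$, where $M\ge1$. The entries of $R$ and $S$
are rational in $y$, with coefficients that are smooth functions of $s$ with values
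in $\A_\sigma$. For $y,\tilde y$ in the ball of radius $r$ of $\A_{\sigma_s}$, we
assume that the denominators are invertible and that, in the norm of that space,
$$
\|R(s,0)\|\le\Gamma r,\qquad\|R(s,y)-R(s,\tilde y)\|\le\Gamma\|y-\tilde y\|,
$$
$$
\|S(s,y)\|\le\Gamma,\qquad\|S(s,y)-S(s,\tilde y)\|\le\Gamma r^{-1}\|y-\tilde y\|.
$$

\begin{lemma}\label{cauchy}
If $16M\Gamma\le\delta$ and $4M\|y(0)\|_\sigma\le r$, then (\ref{ck}) has a smooth
solution on $[0,1]$ with
$$
\|y(s)\|_{\sigma_s}\le r\quad\mbox{and}\quad
\|y(s)-y_0(s)\|_{\sigma_s}\le6M\Gamma r/\delta ,
$$
where $y_0'=\Lambda y_0$ and $y_0(0)=y(0)$.
\end{lemma}

\proof We use the norm
$[y]=\sup_s\|y\|_{\sigma_s}+\delta\int_0^1\|y_\theta\|_{\sigma_s}ds$. Since
$|m|\le2(|k|+|d|)$, the propagator multiplied by the ratio of the weights is at
most $Me^{-\delta|m|(s-s_0)}$. Hence $[y_0]\le2M\|y(0)\|_\sigma\le r/2$. For the
same reason, the solution of $y'=\Lambda y+h$ with $y(0)=0$ has
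$[y]\le2M\int_0^1\|h\|_{\sigma_s}ds$. On the ball $[y]\le r$, the map
$y\mapsto R+Sy_\theta$ into this integral norm is bounded by $3\Gamma r/\delta$ and
has Lipschitz constant at most $3\Gamma/\delta$. As $6M\Gamma/\delta<1/2$,
Duhamel's formula defines a contraction of the ball. Its fixed point satisfies
the estimates. It is smooth in $s$, in any width smaller than $\sigma-4\delta$,
by repeated use of (\ref{ck}).\qed

In our applications the contraction preserves symmetric pairs, so the solutions
are symmetric.
\vspace{1ex}

If we put $a=0$ in $(S)$, then $\kappa'=0$, $\alpha'=qH$ and $Y'=H_\theta$. Thus the
state is constant, however $c$ varies. Denote by $(K_0,Y_0)$ this solution, which
is given by (\ref{state}). A \emph{crease} is a piece $0\le s\le1$ on which $c$
varies and $a$ is very small.

\begin{lemma}\label{crease}
Let $0<5\delta<\sigma\le2$. Suppose that $M\ge2$ bounds $1/\delta$ and the norms in
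$\A_\sigma$ of $(1-c)/q^2$, $c'/q^2$, $K_0$, $1/K_0$ and $Y_0$ for $0\le s\le1$.
There is an absolute constant $C$ such that, if $0<a\le\nu\le M^{-C}$, then $(S)$
has a solution with the same initial value as $(K_0,Y_0)$ and
$$
\|(K-K_0,Y-Y_0)\|_{\sigma-5\delta}\le2M\nu^{1/4}.
$$
\end{lemma}

\proof Set $y_1=K_0(K-K_0)$ and $y_2=\sqrt\nu\,(Y-Y_0)$. Write $G=-c'/q^2$ and
$E=((\beta c)_\theta/q^2-Y^2)/K$, so that $H=G/K+aE$. Then $(S)$ becomes
\begin{align*}
y_1'&=\frac{cG(K-K_0)^2}{KK_0}+aK_0\big(cE-Y_\theta+(\beta K)_\theta\big),\\
y_2'&=\sqrt\nu\,\big(G/K-G/K_0\big)_\theta
+a\sqrt\nu\,\big(E_\theta+cY+(\beta Y)_\theta\big).
\end{align*}
We have $\|\beta\|_\sigma\le q^2M$. In width $\sigma-\delta$, the given functions
that occur here and their $\theta$-derivatives are therefore bounded by a fixed
power of $M$. At $y=0$ the right hand sides are $O(M^C\nu)$. The first term is
quadratic in $y_1$. In every other term the dependence on $y$ and $y_\theta$ carries
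a factor of size at most $\sqrt\nu$. Thus Lemma \ref{cauchy} applies with
$\Lambda=0$, $y(0)=0$, $r=\nu^{3/4}$ and $\Gamma=M^C\nu^{1/4}$.\qed

The cap will be built in stages indexed by a large integer $j$. At stage $j$ we use
\begin{equation}\label{param}
q=1/j!,\qquad\nu=2^{-j},\qquad\delta=j^{-2},\qquad N=j^A,\qquad\e=N^{-8B},
\end{equation}
adding a subscript $j$ when needed. The positive integers $B$ and $A$ are chosen
large, in this order, and then $j$ is taken large in terms of both.

We write $x\lesssim y$ or $x=O_*(y)$ if $|x|\le N^Cy$ for large $j$, where $C$ is
\emph{independent of $A$ and $B$}. A quantity is \emph{moderate} if it is bounded by
some power of $j$, which may depend on $A$ and $B$. It is \emph{negligible} if it is
$O(j^{-r})$ for every $r$. Thus $q$ and $\nu$ are negligible, while $1/\e$ is moderate.

Two consequences will be used without comment. First, an operator that acts on
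coefficients with polynomial growth in $m$ has norm $O_*(1)$ if we give up a fixed
fraction of $\delta/N$ in width. Second, $\alpha=\arctan(qK/c)$, so that
$W-(Y-K_\theta)$ is negligible when $P$ and $K$ are moderate.

Fix a smooth nondecreasing function $\chi$ on $[0,1]$ that equals $0$ near $0$ and
$1$ near $1$. Each piece is parametrized by $[0,1]$, with $c=\sqrt{1-q^2P}$. Near its
ends $a=\nu$ and $P$ is independent of $s$. Hence pieces with matching values of $P$
fit together to give smooth controls, and then smooth solutions. To pass from $P_0$
to $P_1$ we use the crease with $a=\nu$ and $P=(1-\chi)P_0+\chi P_1$. If $P$, $W$ and
$(P+2X)^{\pm1/2}$ are moderate, then by Lemma \ref{crease} this changes the state
negligibly, at the cost of any prescribed fraction of $\delta/N$ in width.
In the next two lemmas $1\le\sigma\le2$.

\begin{lemma}\label{annulus}
Let $t(s)=t_0+T\chi(s)$ with $0\le T\le C$, and take the controls $a=t'+\nu$ and
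$P=p(t(s))^2$. Assume that either $p$ is constant with $p^{\pm1}\lesssim1$, or
$p=e^{15t}$ with $0\le t\le L$. If the initial state has $\|u\|_\sigma\lesssim\e$,
then $(S)$ has a solution on the piece. Its final state differs from the one given
by (\ref{model}) by $O_*(\e^2)$ in width $\sigma-\delta/N$.
\end{lemma}

\proof Here $\beta=0$ and $H=(pp'/c-aY^2)/K$. For $y=(p(K-p),Y)$, the system is
$$
y_1'=-apY_\theta+\frac{p'(K-p)^2-acpY^2}{K},\qquad Y'=H_\theta+acY .
$$
We take as $y'=\Lambda y$ the system
\begin{equation}\label{lin}
y_1'=-t'pY_\theta,\qquad Y'=-p'p^{-2}y_{1\theta}+t'Y .
\end{equation}
The remaining terms either vanish to second order, with coefficients $O_*(1)$,
or carry one of the negligible factors $\nu$ and $1-c$.

Put $\delta_1=\delta/(10N)$. If $p$ is constant, then (\ref{lin}) is triangular and
its propagator is bounded by
$C(1+p|m|(s-s_0))\lesssim e^{\delta_1|m|(s-s_0)}$. If $p=e^{15t}$, then
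$Z_1=\sqrt{15}\,y_1/p^2$ and $Z_2=Y/p$ satisfy the symmetric hyperbolic system
$$
Z_1'=-t'(\sqrt{15}\,Z_{2\theta}+30Z_1),\qquad
Z_2'=-t'(\sqrt{15}\,Z_{1\theta}+14Z_2),
$$
whose propagator is bounded uniformly in $m$. So Lemma \ref{cauchy} applies with
$\delta_1$ in place of $\delta$, with $M\lesssim1$ and with $r,\Gamma\lesssim\e$. It
shows that $y$ agrees with a solution of (\ref{lin}) up to $O_*(\e^2)$.

By (\ref{state}) we have $(X,W)=(y_1,Y-y_{1\theta}/p)+O_*(\e^2)$. The linear
substitution in this formula turns (\ref{lin}) into (\ref{model}).\qed

A \emph{terrace} consists of a crease that lowers the slope to the order of
$\sqrt\e$, a narrow band, and a crease that restores the slope.

\begin{lemma}\label{terrace}
Let $0\le t\le L$, $0\le\mu\le1$ and $z=\cosh\eta$ with $\sigma+\delta\le\eta\le2$.
Let $\varphi(\theta)$ be even with $\|\varphi\|_\sigma\le N^{-B/2}$. Suppose that
$P=e^{30t}$ and that the state is
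$$
u=\e(U(t)u_*+v)\quad\mbox{with}\quad\|v\|_\sigma\le N^{-B}.
$$
Then there is a terrace, ending with the same $P$, on which $(S)$ has a solution
whose final state $u^+$ satisfies
$$
\Big\|u^+-u-\e\mu\big(0,\Lo\sqrt{z+\varphi-\cos\psi}\,\big)\Big\|_{\sigma-\delta/N}
\lesssim\e\mu\|v\|_\sigma+\e^{3/2}.
$$
\end{lemma}

\proof Set $\Delta^2=2\e e^{6t}$ and use a crease to pass to
$P=\Delta^2(z+\varphi)$. By (\ref{base}), along this crease
$$
K_0^2=\Delta^2\big(\tilde z-\cos\psi+\chi\varphi+e^{-6t}v_1\big),
$$
where $\tilde z(s)\ge z$ is a moderate number and $v_1$ is the first component
of $v$. By (\ref{root}) and the binomial series, $K_0^{\pm1}$ is moderate. Hence the
state changes negligibly. At the end of the crease, up to a negligible term,
\begin{equation}\label{bottom}
K=\Delta\sqrt{z+\varphi-\cos\psi+e^{-6t}v_1},
\end{equation}
and $Y=K_\theta+O_*(\e)$. In particular $K/\Delta$, $\Delta/K$ and $Y/\Delta$ are
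$O_*(1)$.

On the band we keep $P$ fixed and take $a=\tau\chi'+\nu$, where
$\tau=\e\mu/\Delta\le\sqrt\e$. Now $c'=0$ and
$(\beta c)_\theta/q^2\lesssim\Delta^2$. Consider the unknown
$y=(K-K(0),Y-Y(0))/\Delta$. In its equation every term is $a$ times an expression
with coefficients $O_*(1)$. Lemma \ref{cauchy} with $\Lambda=0$, $r=\e^{1/4}$ and
$\Gamma\lesssim\e^{1/4}$ gives $y=O_*(\sqrt\e)$. Thus $K$ and $Y$ vary by $O_*(\e)$
on the band, and $X=(K^2-P)/2$ varies by $O_*(\e^{3/2})$. Moreover, $(S)$ gives
$$
(Y-K_\theta)'=a(cY+Y_{\theta\theta})+((1-c)H)_\theta
+a\big(\beta Y-(\beta K)_\theta\big)_\theta .
$$
Since $1-c$ and $\beta$ are negligible and $Y=K(0)_\theta+O_*(\e)$, the increment
of $W$ is $\tau\Lo K(0)+O_*(\e^{3/2})$. By (\ref{bottom}) and (\ref{root}), this
agrees with the stated increment within the stated error.

A second crease, estimated like the first, restores $P$. We have made a bounded
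number of steps, and we allot to each an equal part of the width $\delta/N$.\qed

\section{The proof of Theorem \ref{main}}

Each stage has two parts. The first reduces the error and the second reduces
the scale. All the curves below are closed, by Proposition \ref{gc}.
\vspace{1ex}

We say that \emph{condition $(H_j)$ holds in width $\sigma$} if, at scale $q_j$,
we have $P=1$ and the state is symmetric with
$$
\|u-\e_ju_*\|_\sigma\le\e_jN_j^{-3B}.
$$
Fix a compact set ${\cal K}\subset\{x<0\le w\}$ that contains $(-1,0)$ and a
neighborhood of $(-e^{6L},e^{-9L})$.

\begin{proposition}\label{correct}
Suppose that $(H_j)$ holds in a width $\sigma\in[3/2,2]$. Then the solution can be
continued through $O(N)$ pieces so that at the end $P=e^{30L}$ and
\begin{equation}\label{good}
\|u-\e(x\cos\psi,w\sin\psi)\|_{\sigma'}\lesssim\e N^{-4B}
\end{equation}
for some $(x,w)\in{\cal K}$, where $\sigma'=\sigma-C\delta$.
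\end{proposition}

\proof Write the initial state as $\e(u_*+v_0)$. By Proposition \ref{mean} we have
$\|\bar v_0\|_{\sigma-\delta}\lesssim\e$. Let $z_i$, $h_i$ and $g_i$ be given by
Proposition \ref{inverse} for the pair $\bar v_0-v_0$. Set
$$
\varphi_i=2N^{2B}g_i/b\;\;\mbox{for}\;\;t\in J,\qquad
\varphi_i=0\;\;\mbox{for}\;\;t\notin J .
$$
Then $\|\varphi_i\|_{\sigma-\delta}\lesssim N^{-B}$.

Divide the Moutard annulus $0\le t\le L$ at the points $t_k=k/N$, and realize each
part as in Lemma \ref{annulus}. At each interior point $t_k$ insert two terraces,
one for each $i=1,2$, with
$$
z=z_i,\qquad\varphi=\varphi_i(t_k,\cdot),\qquad\mu=N^{-2B-1}b(t_k).
$$
This makes at most $3LN$ steps. We start in width $\sigma-3\delta$ and allot
$2\delta/N$ to each step. Half of it is used in Lemma \ref{annulus} or
Lemma \ref{terrace}, and the other half serves to bound the operators
$U(t)U(t_k)^{-1}$.

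Write the current state as $\e(U(t)u_*+v)$. As long as $\|v\|\le N^{-B}$, the two
lemmas apply with uniform constants. Each step then adds $O_*(N^{-2B})$ to the
linear evolution of $v$. Now $v$ is the sum of $U(t)v_0$ and of these increments,
each acted on by a single operator $U(t)U(t_k)^{-1}$. Hence
$\|v\|\lesssim N^{-2B}$, with an exponent in $\lesssim$ that does not depend on the
step. For large $B$ this implies $\|v\|\le N^{-B}$. By induction, the solution
exists to the end and $\|v\|\lesssim N^{-2B}$ throughout.

With this bound, the errors in both lemmas are $O_*(\e N^{-4B})$. Also,
by (\ref{root}),
$$
\sqrt{z_i+\varphi_i-\cos\psi}=h_i+\varphi_i/(2h_i)+O_*(N^{-2B}).
$$
Therefore the final state is
\begin{equation}\label{final}
\e\,U(L)\Big(u_*+v_0+\frac1N\sum_kZ(t_k)\Big)+O_*(\e N^{-4B}),
\end{equation}
where
$$
Z(t)=\sum_{i=1}^2U(t)^{-1}\big(0,\Lo(N^{-2B}b\,h_i+g_i/h_i)\big).
$$

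The function $Z$ is smooth, with compact support in $(0,L)$. It satisfies
$\|\partial_t^rZ\|_{\sigma-4\delta}\le j^{C_r}N^{-2B}$, where $C_r$ depends only
on $r$. By the Euler--Maclaurin formula, the Riemann sum in (\ref{final}) differs
from $\int Z\,dt$ by $O(j^{C_r}N^{-2B-r})$. We take $r=2B$ and choose $A\ge C_{2B}$.
Then the difference is $O_*(N^{-4B})$.

By (\ref{solve}), the terms with $g_i$ contribute $\bar v_0-v_0$ to $\int Z\,dt$.
As for the other terms, $h_i$ is a cosine series in $\psi$ alone. Its constant term
is annihilated by $\Lo$, and the terms $\cos n\psi$ with $n\ge2$ contribute nothing
by Lemma \ref{moments}$(i)$. What remains is a pair $(x_1\cos\psi,w_1\sin\psi)$ with
$x_1,w_1=O(N^{-2B})$. Since $\bar v_0=O_*(\e)$, we conclude from (\ref{base}) and
(\ref{final}) that (\ref{good}) holds.\qed

\begin{proposition}\label{rescale}
Suppose that, at scale $q_j$, the function $P$ is a constant in $[1,e^{30L}]$ and
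(\ref{good}) holds in a width $\sigma'\in[3/2,2]$. Then the solution can be continued
through nine pieces so that at the end $a=\nu_{j+1}$ and $(H_{j+1})$ holds in width
$\sigma'-C\delta$.
\end{proposition}

\proof Apply Lemma \ref{cones} to $(x,w)$ with
$$
x_*=\frac{\e_{j+1}}{\e_j(j+1)^2},\qquad w_*=\frac{\e_{j+1}}{\e_j(j+1)}.
$$
Since $\e_{j+1}/\e_j\to1$, the four slopes lie in $[1/C,Cj]$. Realize each cone by
Lemma \ref{annulus}, preceded by a crease that adjusts the slope. A last crease
takes $P$ to $(j+1)^{-2}$, and on it we let $a=(1-\chi)\nu_j+\chi\nu_{j+1}$. All five
creases have negligible effect, because on them $X\lesssim\e$ and $P\ge(j+1)^{-2}$.

By (\ref{cone}), each cone multiplies the error by $O_*(1)$, and it adds
$O_*(\e^2)$. Passing to the scale $q_{j+1}=q_j/(j+1)$, we obtain $P=1$ and
$$
\|u-\e_{j+1}u_*\|\le\e_jN_j^{C-4B},
$$
with $C$ independent of $A$ and $B$. If $B\ge C+1$ and $j$ is large, this implies
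$(H_{j+1})$.\qed

\noindent\emph{Proof of Theorem \ref{main}:} Fix $B$ and $A$ as required above. Take
$j_0$ large, and let $q=q_{j_0}$ and $\e=\e_{j_0}$.

We start at $s=0$ with $\rho=1$, $c=0$, $K=\kappa/q$ and $Y=0$. These are the data
of the vertical cylinder over $\gamma_\lambda$, and the state is $(X,0)$. The first
piece is a crease with $c=\chi(s)\sqrt{1-q^2}$ and constant $a=\nu_0<\nu_{j_0}$.
Along it $P\ge1$ and $X$ is small. Hence the hypotheses of Lemma \ref{crease} hold,
in any width less than $2$, with some $M$ independent of $\nu_0$. So the solution
tends to $(K_0,Y_0)$ as $\nu_0\to0$. Near $s=0$ we have $c=0$, and there $(K_0,Y_0)$
solves $(S)$ exactly. The contraction in Lemma \ref{cauchy} then keeps $y=0$ near
$s=0$. Thus the surface begins as the cylinder, which gives $(i)$.

Choose $\nu_0$ small, and add a crease with $P=1$ on which $a$ increases from $\nu_0$
to $\nu_{j_0}$. Since $\e^{3/2}=\e N^{-4B}$, admissibility shows that (\ref{good})
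now holds in width $7/4$ with $(x,w)=(-1,0)$. Proposition \ref{rescale} gives
$(H_{j_0+1})$. From then on we apply Propositions \ref{correct} and \ref{rescale}
alternately. The total loss of width is $C\sum_{j\ge j_0}j^{-2}<1/4$, so the process
never stops. We obtain controls independent of $\lambda$ and a solution of $(S)$ for
all $s\ge0$, smooth in $(s,\theta,\lambda)$.

We claim that the surface closes smoothly at $s=\infty$. Let $T=\int_0^sa$. In each
stage after the first, $T$ increases by an amount between $L$ and a fixed constant.
Thus $T\to\infty$, and $T\le Cj$ at stage $j$. At that stage each derivative of $a$,
$(1-c)/q_j^2$ and $\beta/q_j^2$ is moderate, by construction. The functions $K$, $1/K$
and $Y$ are moderate in $\A_1$. It follows from $(S)$ that each derivative of $K,Y,H$
in $(s,\theta,\lambda)$ is moderate as well. Finally,
$\partial_T=a^{-1}\partial_s$ with $a\ge2^{-j-1}$. Consequently, any fixed derivative
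in $(T,\theta,\lambda)$ of the functions
$$
1-c,\qquad\beta,\qquad q_jK,\qquad q_jY,\qquad q_jH/a
$$
is at most $C^j/j!$ at stage $j$. Hence it decays faster than every power of
$r=e^{-T}$.

Take $(r,\theta)$ as polar coordinates on the unit disc $D$. We have
$d\log(\rho/r)/dT=1-\bar c$. So $\rho/r$ tends to a positive constant $\rho_\infty$,
and the difference vanishes to infinite order at $r=0$. It follows that the metric
(\ref{metric}) differs from $\rho_\infty^2(dr^2+r^2d\theta^2)$ by a tensor that
vanishes to infinite order at the origin. The second fundamental form
$\omega^1\omega_{13}+\omega^2\omega_{23}$ also vanishes to infinite order there,
together with its $\lambda$-derivatives. Both tensors therefore extend smoothly to
$D$, and they satisfy the Gauss and Codazzi equations by continuity. Bonnet's theorem,
with the frame prescribed at one boundary point, gives the isometric bending
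$f_\lambda\colon D\to\R^3$. This proves the claim.

It remains to verify $(ii)$. For large $j_0$ the curves $\gamma_\lambda$ are
$C^1$-close to the unit circle, so $-\<\gamma_\lambda,{\bf n}\>\ge1/2$. Their binormal
is ${\bf b}=(0,0,1)$. On the first crease, (\ref{forms}) shows that as $\nu_0\to0$ we
have, uniformly,
$$
f_\lambda\to\gamma_\lambda,\qquad e_3\to\sin\alpha\,{\bf n}+\cos\alpha\,{\bf b},
$$
where $\alpha=\arccos(c/\kappa)$ decreases from $\pi/2$ to $O(q)$. Hence
$\<o-f_\lambda,e_3\>\ge1/4$ there when $\nu_0$ is small.

After the first crease, the total variation of $e_3$ along an $s$-line is at most
$\sum_{j\ge j_0}j^C/j!$, again by (\ref{forms}). So $e_3={\bf b}+o(1)$ as
$j_0\to\infty$. The $s$-lines have length $\int\rho\sqrt{1+\beta^2}\,dT\le2$. Thus
$f_\lambda$ is bounded and has height $o(1)$ on this part of the disc. We conclude
that $\<o-f_\lambda,e_3\>=\ell+o(1)>0$ there.\qed

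\section{The closed surfaces}

To finish, we choose an admissible family whose area varies and cap the
corresponding cylinders.
\vspace{1ex}

\noindent\emph{Proof of Theorem \ref{main0}:} Let $q$ and $\e$ be small numbers as in
Theorem \ref{main}. Consider the plane curves $\gamma_\lambda$ of unit speed with
curvature
$$
\kappa=1-q^2\e\big(\cos(2\theta-\lambda)+\e\cos2\theta\big).
$$
The tangent turns by $\pi$ over any interval of length $\pi$. Hence the curves are
closed and convex of length $2\pi$. We place them smoothly in $\lambda$ with centroid
at the origin. Since $X=-\e\cos\psi+O(\e^2)$ in $\A_2$, the family is admissible.

Let ${\cal S}(x)$ be the area enclosed by the curve with curvature $1-x\cos2\theta$,
where $|x|<1$. This function is real analytic. We have ${\cal S}(0)=\pi$, and
${\cal S}(x)<\pi$ for $x\ne0$ by the isoperimetric inequality. So ${\cal S}$ is not
constant on any interval. The area enclosed by $\gamma_\lambda$ is
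${\cal S}(q^2\e|\e+e^{i\lambda}|)$, and therefore it is not constant in $\lambda$.

For $\ell=1,2$, join the cap $f_\lambda$ of Theorem \ref{main}, the cylinder
$\gamma_\lambda\times[0,2\ell]$ and the mirror image of the cap in the plane
$x_3=\ell$. By part $(i)$ of that theorem, the result is an isometric bending
$F^\ell_\lambda$ of a smooth Riemannian sphere. By part $(ii)$ and the convexity of
$\gamma_\lambda$, no tangent plane passes through $o=(0,0,\ell)$. Radial projection
from $o$ is thus a local diffeomorphism between two-spheres, hence a diffeomorphism.
It follows that every $F^\ell_\lambda$ is a star-shaped embedding.

Let $V_\ell(\lambda)$ be the enclosed volume. It equals the flux of the vector field
$(x_1,x_2,0)/2$, which is invariant under vertical translations. The caps therefore
contribute equally to $V_1$ and $V_2$, and
$$
V_2(\lambda)-V_1(\lambda)=2\,{\cal S}(q^2\e|\e+e^{i\lambda}|).
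$$
The right hand side is not constant. Hence at least one of the bendings $F^1$ and
$F^2$ changes the volume.\qed

\begin{thebibliography}{99}

\bibitem{al} V. Alexandrov, \emph{Remarks on Sabitov's conjecture that volume is
stationary under infinitesimal bending of a surface}, Siberian Math. J. 30 (1989).

\bibitem{ar} F. Almgren and I. Rivin, \emph{The mean curvature integral is invariant
under bending}, Geom. Topol. Monogr. 1 (1998).

\bibitem{b1} D. Bleecker, \emph{Volume increasing isometric deformations of convex
polyhedra}, J. Differential Geom. 43 (1996).

\bibitem{b2} D. Bleecker, \emph{Isometric deformations of compact hypersurfaces},
Geom. Dedicata 64 (1997).

\bibitem{cv} S. Cohn-Vossen, \emph{Unstarre geschlossene Fl\"achen},
Math. Ann. 102 (1930).

\bibitem{co} R. Connelly, \emph{A counterexample to the rigidity conjecture for
polyhedra}, Publ. Math. IH\'ES 47 (1977).

\bibitem{csw} R. Connelly, I. Sabitov and A. Walz, \emph{The bellows conjecture},
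Beitr\"age Algebra Geom. 38 (1997).

\bibitem{dv} M. Dajczer and Th. Vlachos, \emph{The infinitesimally bendable Euclidean
hypersurfaces}, Ann. Mat. Pura Appl. 196 (2017); arXiv:1701.06216.

\bibitem{ft} C. Foias and R. Temam, \emph{Gevrey class regularity for the solutions
of the Navier--Stokes equations}, J. Funct. Anal. 87 (1989).

\bibitem{ga} A. Gaifullin, \emph{Generalization of Sabitov's theorem to polyhedra of
arbitrary dimensions}, Discrete Comput. Geom. 52 (2014).

\bibitem{gq} M. Ghomi, H. Qiu, M. Raffaelli and Y. Zhang, \emph{Nonrigidity of smooth
tight surfaces}, arXiv:2611.17269.

\bibitem{mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear
differential equations II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).

\bibitem{ni} T. Nishida, \emph{A note on a theorem of Nirenberg},
J. Differential Geom. 12 (1977).

\bibitem{pl} A. Pli\'s, \emph{A smooth linear elliptic differential equation without
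any solution in a sphere}, Comm. Pure Appl. Math. 14 (1961).

\bibitem{ru} D. Russell, \emph{Nonharmonic Fourier series in the control theory of
distributed parameter systems}, J. Math. Anal. Appl. 18 (1967).

\bibitem{sa} I. Sabitov, \emph{The volume as a metric invariant of polyhedra},
Discrete Comput. Geom. 20 (1998).

\bibitem{ya} S.-T. Yau, \emph{Problem section}, Seminar on Differential Geometry,
Ann. of Math. Stud. 102, Princeton Univ. Press, 1982.

\end{thebibliography}
\end{document}
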